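# Sharp extinction and switching times without reversibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor $1+o(1)$, the mean lifetime of a metastable state of a density-dependent Markov chain or a small-noise diffusion, in any dimension. The state may end by extinction or by crossing a saddle. We do not assume reversibility, a known invariant measure, smoothness of the quasipotential at the exit, or uniqueness or nondegeneracy of optimal paths. This gives sharp extinction times for the SIRS model, the SIR model with demography and multitype birth-and-death processes. It also gives an Eyring–Kramers law for non-gradient bistable systems, which contains the formula predicted by Bouchet and Reygner.

## 1. Introduction

A density-dependent Markov chain of size $K$ stays near a stable equilibrium of its fluid limit for an exponentially long time $\tau$. It then dies out or switches to another equilibrium. Prodhomme [P] shows that a Gaussian process approximates the chain on time scales $e^{o(K)}$, and notes that this approximation cannot reach the scale of $\tau$. Large deviation theory gives $\mathbb E\tau=e^{KS+o(K)}$ [FW, SW, BP], which leaves an unbounded factor undetermined.

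**Known results on extinction.** Sharp asymptotics are known for one-dimensional birth-and-death chains, which are reversible [CCM1, HYZ]. Precise formulae have been derived for multitype models with a special reversibility-type structure [BC]. For a general class of multitype processes, Chazottes, Collet and Méléard [CCM2] prove $e^{c_1K}\le\mathbb E\tau\le e^{c_2K}$, and explain that their one-dimensional method is lost when $d\ge2$. For the SIRS model and the SIR model with demography, the rigorous results are logarithmic [BP]. There is also a large formal WKB literature [KM, AM].

**Known results on switching.** The Eyring–Kramers law is proved for reversible diffusions [BEGK] and for non-reversible processes with a given Gibbs invariant measure [LaS, LMS, LM, LeS, BLM]. Lee and Seo [LeS, §1] state the case of a general drift as an open problem. Formulae for it were derived formally by Maier and Stein [MS], and by Bouchet and Reygner [BR], who assume a smooth quasipotential at the saddle. The closest rigorous non-Gibbsian result [LMN] treats exit through a non-characteristic boundary, so that no saddle is crossed.

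**What is new.** Theorem 1 gives an asymptotic equivalent of $\mathbb E\tau$ in both problems. Its hypotheses concern only the coefficients and the phase portrait of the fluid limit. Theorem 2 evaluates this equivalent. In particular, analytic coefficients always give
$$\mathbb E\tau\sim CK^{\alpha}(\log K)^{-k}e^{KS}.$$
We treat phase portraits with a single exit point. We do not decide whether the optimal paths of a particular multidimensional model are nondegenerate. Only parts (c) and (d) of Theorem 2 need information of that kind.

**Method.** We measure the probability flux on a small shell around the stable equilibrium. The quasipotential is always smooth there [DD]. The remaining cost to reach the target turns out to be smooth near every optimal path, by an argument from weak KAM theory [Fa]. A maximum principle then upgrades a large deviation upper bound to sharp asymptotics. We also borrow ideas from rigorous WKB expansions [FJ, Mi], the error-function ansatz of [BLM], and flux identities [EV, LeS].

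## 2. Setting and results

"Smooth" means $C^\infty$. A *sink* is a zero of a vector field at which all eigenvalues of the Jacobian have negative real part. The constants $c,C>0$ do not depend on $K$, and $A:B=\operatorname{tr}(AB)$.

### 2.1 The processes

The process $X$, with generator $L$, is of one of two kinds.

**(J) Density-dependent chains.** Let $P=\{x\in\mathbb R^d:l_j(x)\ge0\ \forall j\}$ be a polyhedron with nonempty interior. The finitely many affine functions $l_j$ have integer gradients, and $K\to\infty$ through values with $Kl_j(0)\in\mathbb Z$. A finite set $E\subset\mathbb Z^d\setminus\{0\}$ generates $\mathbb Z^d$ as a semigroup.

Each rate $\beta_\xi$, $\xi\in E$, is a nonempty finite sum of terms $f\prod_jl_j^{k_j}$, where $k_j\in\mathbb Z_{\ge0}$ and $f$ is smooth and positive near $P$. We require $\nabla l_j\cdot\xi\ge-1$. In case of equality, $l_j$ must be a factor of every term of $\beta_\xi$. On $P\cap K^{-1}\mathbb Z^d$, set
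$$Lf(x)=K\sum_\xi\beta_\xi(x)\big[f(x+\xi/K)-f(x)\big],\qquad H(x,p)=\sum_\xi\beta_\xi(x)(e^{p\cdot\xi}-1).$$

**(D) Diffusions.** Here $P=\mathbb R^d$ with $d\ge2$, the coefficients $F,A$ are smooth, and $A$ is positive definite:
$$L=F\cdot\nabla+\tfrac1{2K}A:D^2,\qquad H(x,p)=F\cdot p+\tfrac12p\cdot Ap.$$

In both cases $F=H_p(\cdot,0)$ is the drift of the fluid limit, and $A=H_{pp}(\cdot,0)$.

We assume that $F$ has a sink $x_*$ in the interior of $P$. If $P$ is unbounded, we also assume that there is a smooth $m\ge0$ with compact sublevel sets such that, for large $K$,
$$Le^{Km}\le-cKe^{Km}\quad\text{on }\{m>R_0\}.\tag{1}$$
If $P$ is bounded, put $m=R_0=0$.

Let $\tau$ be the hitting time of a target $\mathcal T$, in one of two situations.

**(Sw) Switching.** Every orbit of $F$ in $P$ converges to $x_*$, to a second interior sink $x'$, or to an interior hyperbolic saddle $z$. The saddle has exactly one unstable eigenvalue $\mu$, and its two unstable branches converge to $x_*$ and $x'$. The target is a small closed ball around $x'$. Put $\nu=\frac12$.

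**(Ex) Extinction**, for kind (J). The coordinates $x_i$, for $i$ in a nonempty set $I$, are among the $l_j$, and $\mathcal T=P\cap\{x_I=0\}$. Put $\nu=0$. We assume:

1. If $\xi_I\ne0$, every term of $\beta_\xi$ has a factor $x_i$ with $i\in I$. Thus $\mathcal T$ is absorbing.
2. Orbits in $P\setminus\mathcal T$ converge to $x_*$. Orbits in $\mathcal T$ converge to a point $z$, which is a sink of $F$ restricted to $\{x_I=0\}$.
3. Consider the branching process in which each individual of type $i\in I$ causes the change $\xi_I\neq0$ at rate $\partial_i\beta_\xi(z)$. It is irreducible, and its extinction probabilities satisfy $0<q_i<1$.

### 2.2 The ingredients of the formula

Let $\mathcal L(x,u)=\sup_p(p\cdot u-H(x,p))$, and let $\mathcal A(\gamma)=\int\mathcal L(\gamma,\dot\gamma)\,dt$ be the action. Define
$$W(x)=\inf\Big\{\mathcal A(\gamma):\ \gamma:[0,\infty)\to P,\ \gamma(0)=x,\ \lim_{t\to\infty}\gamma(t)\in\mathcal T\Big\},\qquad S=W(x_*).$$
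A path that hits $\mathcal T$ can be continued at no cost, so $W=0$ on $\mathcal T$.

Let $\Sigma$ solve $M\Sigma+\Sigma M^T+A(x_*)=0$, where $M=DF(x_*)$. Section 3 establishes the following facts.

- We have $0<S<\infty$. Near $x_*$ there is a smooth $V$ with $H(x,\nabla V)=0$, $V(x_*)=0$, $\nabla V(x_*)=0$ and $D^2V(x_*)=\Sigma^{-1}$. There, $\Psi:=V+W-S\ge0$.
- Let $\mathcal R$ be the set of interior points with $0<W<S$ near which $W$ is smooth. It is forward invariant under $v=H_p(x,-\nabla W)$, and all its $v$-orbits converge to $z$.
- For small $r>0$, the compact set $\mathcal M=\{r\le V\le2r,\ \Psi=0\}$ is nonempty and lies in $\mathcal R$. On it, $v\cdot\nabla V>0$. It consists of arcs of $v$-orbits running from $x_*$ to $z$. We call these orbits *instantons*.

Define $a>0$ near $x_*$ and $b>0$ on $\mathcal R$ by
$$H_p\cdot\nabla\log a=-\operatorname{tr}H_{px}-\tfrac12H_{pp}:D^2V\quad\text{at }p=\nabla V,\qquad a(x_*)=1,\tag{2}$$
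$$H_p\cdot\nabla\log b=\tfrac12H_{pp}:D^2W\quad\text{at }p=-\nabla W.\tag{3}$$
We normalize $b$ along each $v$-orbit by $b\to1$ in (Ex), and by $b\sqrt{4\pi W}\to1$ in (Sw).

Finally, let $\omega$ be the probability density on $(r,2r)$ proportional to $\exp\big(-\frac1{s-r}-\frac1{2r-s}\big)$, extended by zero.

### 2.3 Main results

**Theorem 1.** *Fix a sufficiently small $r>0$ and a sufficiently small neighbourhood $U$ of $\mathcal M$. Put*
$$\Lambda_K=\frac{K^{-\nu}(K/2\pi)^{d/2}}{\sqrt{\det\Sigma}}\int_U\omega(V)\,a\,b\,(v\cdot\nabla V)\,e^{-K(V+W)}\,dx.$$
*Then $\Lambda_K\mathbb E_x\tau\to1$, and $\Lambda_K\tau$ converges in law to a mean-one exponential variable. Both limits are uniform for $x$ in compact subsets of the basin of $x_*$.*

Call an instanton *nondegenerate* if $D^2\Psi$ has rank $d-1$ on it. Write $\det'$ for the product of the nonzero eigenvalues.

**Theorem 2.** *Let $x$ be as in Theorem 1.*

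*(a) One always has $cK^{\nu-d/2}e^{KS}\le\mathbb E_x\tau\le CK^{\nu-1/2}e^{KS}$.*

*(b) If the coefficients are real analytic, there are $C>0$, a rational $\alpha\in[\nu-\frac d2,\nu-\frac12]$ and an integer $0\le k<d$ such that*
$$\mathbb E_x\tau\sim CK^\alpha(\log K)^{-k}e^{KS}.$$

*(c) If all instantons are nondegenerate, there are finitely many. The quantity $c_\gamma=ab|v|/\sqrt{\det'D^2\Psi}$ is constant along each instanton $\gamma$, and*
$$\mathbb E_x\tau\sim\frac{\sqrt{2\pi\det\Sigma}}{\sum_\gamma c_\gamma}\,K^{\nu-1/2}e^{KS}.$$

*(d) In (Sw), suppose that the instanton $\gamma$ is unique. Suppose also that $V$ extends to a smooth solution of $H(x,\nabla V)=0$ near the closure of $\gamma$, with $D^2V(z)$ invertible. Then*
$$\mathbb E_x\tau\sim\frac{2\pi}\mu\sqrt{\frac{|\det D^2V(z)|}{\det D^2V(x_*)}}\,\exp\Big(\int_{\mathbb R}\big(\operatorname{tr}H_{px}+\tfrac12H_{pp}:D^2V\big)\,dt\Big)\,e^{KS},$$
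*where the integral is taken along $(\gamma,\nabla V(\gamma))$.*

For diffusions, (d) is the formula of [BR].

**Examples.** The following models satisfy (Ex) with polynomial rates, so (a) and (b) hold throughout the supercritical regime. The required global stability is classical [KW, LY, CCM2].

- The SIRS model of [P], on the triangle. The jumps $(-1,1)$, $(0,-1)$, $(1,0)$ have rates $k_1si$, $k_2i$, $k_3(1-s-i)$, with $k_1>k_2$.
- The SIR model with demography, on the quadrant. The jumps $(-1,1)$, $(0,-1)$, $(1,0)$, $(-1,0)$ have rates $k_1si$, $k_2i$, $k_3$, $k_3s$, with $k_1>k_2$. Take $m=s+i$.
- Irreducible multigroup SIS models, and the competition model given as the example in [CCM2].

As a check, take the logistic chain $\beta_1=\lambda x$, $\beta_{-1}=x(1+x)$, $\lambda>1$. Part (c) recovers the known equivalent $\sqrt{2\pi/K}\,(\lambda-1)^{-2}e^{K(\lambda-1-\log\lambda)}$.

## 3. The variational problem

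We use three standard large deviation facts for paths on $[0,T]$, up to their exit from a compact set. For the first two, see [DEW, Theorem 1.1], which allows vanishing rates. For the third, see [FW, Ch. 5] and [SW, Ch. 5].

- The action has compact sublevel sets, and vanishes exactly on orbits of $F$.
- If $x_K\to x$ and $\mathcal F$ is closed, then $\limsup K^{-1}\log\mathbb P_{x_K}(X\in\mathcal F)\le-\inf\{\mathcal A(\gamma):\gamma\in\mathcal F,\ \gamma(0)=x\}$.
- If $\gamma$ lies in the interior and $x_K\to\gamma(0)$, every tube around $\gamma$ has $\mathbb P_{x_K}$-probability at least $e^{-K\mathcal A(\gamma)-o(K)}$.

We also record three elementary properties.

**(A1)** If $H(x,\nabla\phi)\le0$ along $\gamma$, then $\mathcal A(\gamma)$ is at least the increment of $\phi$ along $\gamma$. Equality holds if $H(x,\nabla\phi)=0$ and $\dot\gamma=H_p(\gamma,\nabla\phi)$.

**(A2)** Reaching $\{m\ge R\}$ from $x$ costs at least $R-\max(m(x),R_0)$. Indeed, (1) gives $H(x,\nabla m)\le0$ on $\{m>R_0\}$.

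**(A3)** Staying for time $T$ in a compact subset of $P$ without equilibria costs at least $cT-C$. Indeed, for some $T_0$ no orbit stays in the set for time $T_0$. By compactness, each such period then costs a fixed positive amount.

### 3.1 Local solutions

**Lemma 3.** *(a) The function $V$ exists, and $x_*$ is a sink of $v^-=-H_p(x,\nabla V)$.*

*(b) Near $z$ in $\mathbb R^d$ there is a smooth $w$ with $w(z)=0$ and $H(x,-\nabla w)=0$, such that $z$ is a sink of $v=H_p(x,-\nabla w)$.*

*(c) In (Sw), $w=\zeta^2/2$ with $\zeta$ smooth. The set $\{\zeta=0\}$ is the local stable manifold of $F$, and $\frac12\nabla\zeta\cdot A\nabla\zeta=\mu$ at $z$. We take $\zeta<0$ on the branch leading to $x_*$.*

*(d) In (Ex), $w=0$ on $\{x_I=0\}$. If $y$ denotes the coordinates of $x-z$ outside $I$, then*
$$v_I=B_1x_I+O(|x_I||x-z|),\qquad v_y=B_0y+O(|x_I|+|y|^2).\tag{4}$$
*Here $B_0$ is stable, and $u^TB_1<0$ componentwise for some vector $u>0$.*

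*Proof.* The stable and unstable manifolds of a hyperbolic equilibrium of $\dot x=H_p$, $\dot p=-H_x$ are Lagrangian and lie in its energy level. If the tangent space of such a manifold is a graph over $x$, the manifold is locally the graph of a gradient.

At $(x_*,0)$, the unstable space is $\{\delta x=\Sigma\,\delta p\}$. This proves (a).

In (Sw), use the stable manifold of $(z,0)$. Let $n^TDF(z)=\mu n^T$. A decaying solution of the linearized system has $\delta p$ proportional to $e^{-\mu t}n$, and satisfies $n\cdot\delta x=-n\cdot A\delta p/(2\mu)$. So the stable space is a graph, and
$$D^2w(z)=2\mu\,nn^T/(n\cdot An).$$
The stable manifold of $F$, lifted with $p=0$, lies in the Hamiltonian stable manifold. Hence $w$ and $\nabla w$ vanish on this hypersurface, and Taylor's formula gives (c).

In (Ex), use the point $(z,p_z)$ with $p_z=(\log q,0)$. It is an equilibrium of energy zero, because the extinction probabilities solve
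$$\sum_\xi\partial_i\beta_\xi(z)(e^{p_z\cdot\xi}-1)=0,\qquad i\in I.$$
In the order $(x_I,p_y,y,p_I)$, the linearization is block lower triangular, with diagonal blocks $B_1,-B_0^T,B_0,-B_1^T$. Here $B_0=D_yF_y(z)$ and
$$(B_1)_{ki}=\sum_\xi\partial_i\beta_\xi(z)e^{p_z\cdot\xi}\xi_k.$$
The matrix $B_1$ is irreducible and nonnegative off the diagonal. Put $\theta=-\log q>0$. The inequality $se^{-s}\le1-e^{-s}$ gives $\theta^TB_1\le0$. Equality cannot hold in every coordinate, since then the branching process would conserve its $\theta$-weighted size and could not die out. By the Perron–Frobenius theorem, $B_1$ is stable and $u$ exists.

The equilibrium is therefore hyperbolic. A decaying linearized solution with $\delta x(0)=0$ vanishes, block by block, so the stable space is a graph.

Finally, $\{x_I=0,\ p_y=0\}$ is invariant. Its own stable manifold has dimension $d-|I|$, so it is locally the whole part of the graph above $\{x_I=0\}$. Thus $\partial_yw=0$ there, and (d) follows. ∎

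Clearly $W(\gamma(0))\le\mathcal A(\gamma|_{[0,t]})+W(\gamma(t))$ for every path. The field $v$ preserves $P$, since $\nabla l_j\cdot v\ge0$ on $P\cap\{l_j=0\}$. In (Ex), following $v$ therefore gives $W\le w$ near $z$. In both situations, straight segments now show that $W$ is finite and locally Lipschitz in the interior.

By (A1) applied to $V$, we have $S>0$. Moreover,
$$W\text{ is bounded away from }0\text{ near each point of the basin of }x_*.\tag{5}$$
Indeed, paths whose action tends to zero follow the flow into a neighbourhood of $x_*$, where $W\ge S/2$.

**Lemma 4.** *Near $z$ in $P$, we have $W=w$ in (Ex), and $W=w\mathbf 1_{\{\zeta<0\}}$ in (Sw).*

*Proof.* In (Sw), nearby points with $\zeta>0$ flow to $x'$. By continuity, $W=0$ on $\{\zeta\ge0\}$. In both situations, following $v$ gives $W\le w$.

Suppose that $x_n\to z$, with $\zeta(x_n)<0$ in (Sw), and that admissible paths $\gamma_n$ from $x_n$ have $\mathcal A(\gamma_n)<w(x_n)$. Fix a small closed ball around $z$. By (A1), while $\gamma_n$ remains in the ball,
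$$w(\gamma_n(t))\ge w(x_n)-\mathcal A(\gamma_n)>0.$$
So $\gamma_n$ must leave the ball, at some point $y_n$.

The actions tend to zero and $F(z)=0$, so the exit times tend to infinity. A limit point $y$ of $(y_n)$ therefore has its whole backward $F$-orbit in the ball. In (Ex), this forces $y\notin\mathcal T$, because $z$ is a sink within $\{x_I=0\}$. In (Sw), it places $y$ on the unstable branch with $\zeta\le0$. In both cases $y$ is in the basin of $x_*$. But $W(y_n)\to0$, contradicting (5). ∎

Fix a small open ellipsoid $N\subset\mathbb R^d$ around $z$ on which these lemmas apply. Choose it forward invariant under $v$ and attracted to $z$.

### 3.2 Smoothness along optimal paths

The next lemma will keep optimal paths away from $\partial P$. Write $x^\varepsilon=(1-\varepsilon)x+\varepsilon x_*$.

**Lemma 5.** *In kind (J), let $S'<S$. Then $W(x^\varepsilon)\le W(x)+C\varepsilon$ for small $\varepsilon>0$, uniformly for $x$ in bounded subsets of $\{W\le S'\}$.*

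*Proof.* By convex duality, $\mathcal L(x,u)$ is the minimum of
$$\sum_\xi\big[j_\xi\log(j_\xi/\beta_\xi(x))-j_\xi+\beta_\xi(x)\big]$$
over fluxes $j_\xi\ge0$ with $\sum j_\xi\xi=u$. On compact sets, the minimizer satisfies $\sum j_\xi\le\mathcal L+C$. Also,
$$(1-C\varepsilon)\beta_\xi(x)\le\beta_\xi(x^\varepsilon)\le\beta_\xi(x)+C\varepsilon.$$
Using the fluxes $(1-\varepsilon)j_\xi$, we obtain
$$\mathcal L(x^\varepsilon,(1-\varepsilon)u)\le\mathcal L(x,u)+C\varepsilon(1+\mathcal L(x,u)).$$

Take an admissible path $\gamma$ from $x$ with action at most $W(x)+\varepsilon$. It avoids a fixed neighbourhood of $x_*$, and it stays in a fixed compact set by (A2). By (A3), within a bounded time it comes close to $z$ or, in (Sw), to $x'$. The function $W$ is Lipschitz near those points. Following $\gamma^\varepsilon$ up to that time proves the claim. ∎

Call an interior path *calibrated* if $W(\gamma(s))-W(\gamma(t))=\mathcal A(\gamma|_{[s,t]})$ for all $s<t$. Concatenations of calibrated paths are calibrated. A short calibrated arc starts at each interior point: take a limit of a minimizing sequence.

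In the interior, $H$ is strictly convex and superlinear in $p$. A calibrated path minimizes the action with free duration. By Tonelli's regularity theorem [Fa], it is the projection of a Hamiltonian orbit $(\gamma,p)$ with $H=0$.

Move one endpoint of such an arc to a nearby point $y$, by a perturbation that is affine in time. The first variation formula gives
$$W(y)\le W(x)-p\cdot(y-x)+C|y-x|^2\quad\text{if the arc starts at }(x,p),\tag{6}$$
$$W(y)\ge W(x)-p\cdot(y-x)-C|y-x|^2\quad\text{if the arc ends at }(x,p).\tag{7}$$
For arcs of a fixed small duration, $C$ is locally uniform, because $H=0$ bounds $p$ locally. In particular, $\nabla W(\gamma)=-p$ at intermediate times.

**Proposition 6.** *Let $x_0$ be an interior point with $0<W(x_0)<S$.*

*(a) Each calibrated arc from $x_0$ extends to a calibrated orbit on $[0,\infty)$. Eventually this orbit lies in $N\cap\{W>0\}$, with $p=-\nabla w(\gamma)$.*

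*(b) If $x_0$ is also the end of a calibrated arc, then $W$ is smooth near $x_0$. It is analytic there if $H$ is.*

*Proof.* (a) By concatenation, the arc extends for as long as its Hamiltonian orbit stays in the interior. It stays bounded by (A2). We show that it cannot approach a facet $\{l=0\}$ in finite time.

By the form of the rates,
$$(x_*-x)\cdot\nabla\log\beta_\xi\ge-C+\frac c{l(x)}\mathbf 1_{\{\nabla l\cdot\xi=-1\}}.$$
Put $j_\xi=\beta_\xi(\gamma)e^{p\cdot\xi}$. Hamilton's equations and $p\cdot\dot\gamma=\mathcal L\ge0$ give
$$\frac d{dt}\big[p\cdot(x_*-\gamma)\big]\le C+C\sum_\xi j_\xi-c\sum_{\nabla l\cdot\xi=-1}\frac{j_\xi}{l(\gamma)}\le C(1+\mathcal L)+c\,\frac d{dt}\log l(\gamma).$$
Lemma 5 and $p=-\nabla W$ give $p\cdot(x_*-\gamma)\ge-C$. Integrating, we get $\log l(\gamma(t))\ge-C(1+t)$. So the orbit is defined for all $t\ge0$.

If $p$ vanished at some time, $\gamma$ would be an $F$-orbit with $W$ constant along it. This is impossible, since $W$ tends to $0$ or $S$ along every $F$-orbit. Thus $W(\gamma)$ decreases strictly, and so it stays in $(0,S)$. By (A3), $\gamma$ accumulates at an equilibrium, which can only be $z$. Once $\gamma$ is in $N$, Lemma 4 gives $p=-\nabla w$.

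(b) For $x$ near $x_0$, let $p(x)$ be the initial momentum of some calibrated orbit from $x$. At $x_0$, both (6) and (7) hold, with $p_0=p(x_0)$. Apply (6) at $x$ with $y=x+|x-x_0|n$, where $n$ is a unit vector along $p(x)-p_0$. Comparing with the two-sided estimate at $x_0$ gives
$$|p(x)-p_0|\le C|x-x_0|.\tag{8}$$

Choose $T$ such that the orbit from $(x_0,p_0)$ is above $N\cap\{W>0\}$ at time $T$. Flow a small piece of the graph of $-\nabla w$ backwards for time $T$. This gives a smooth $d$-dimensional manifold $\Gamma$ through $(x_0,p_0)$. By (8) and Lemma 4, it contains $(x,p(x))$ for all $x$ near $x_0$.

By (8) again, the tangent space of $\Gamma$ at $(x_0,p_0)$ projects onto $\mathbb R^d$. So $\Gamma$ is locally a graph, and $p(x)$ is smooth. The function $W$ is Lipschitz, and (6) gives $\nabla W=-p(x)$ almost everywhere. Hence $W$ is smooth. If $H$ is analytic, so are the stable manifold, the flow and $\Gamma$. ∎

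We can now verify the remaining facts in §2.2. The assertions about $\mathcal R$ follow from Proposition 6.

For $x$ near $x_*$, the reversed $v^-$-orbit goes from $x_*$ to $x$ with action $V(x)$. Hence $\Psi\ge0$. By (A1), every admissible path from $x_*$ pays at least $2r$ before it first meets $\{V=2r\}$. Hence $\Psi$ vanishes somewhere on that surface.

If $x\in\mathcal M$, the reversed $v^-$-orbit ending at $x$ is calibrated, so $x\in\mathcal R$. Then $\nabla\Psi(x)=0$. It follows that $v=-v^-$ and $\Psi=0$ along this orbit across the whole shell, and that $v\cdot\nabla V=\mathcal L>0$ there.

From now on, let $\Omega=N\cup\mathcal R$, and extend $w$ to $\Omega$ by $w=W$ on $\mathcal R$. In (Sw), extend $\zeta$ by $\zeta=-\sqrt{2W}$ on $\mathcal R$.

## 4. Rough estimates

We use three small sets $Z_0\subset Z_1\subset Z_2$ at $x_*$. In kind (J), all three consist of the same lattice point, nearest to $x_*$. In kind (D), they are the closed balls around $x_*$ of radii $K^{-3},K^{-2},K^{-1}$ in the norm $|A(x_*)^{-1/2}\,\cdot\,|$.

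Let $\tau_0$ be the hitting time of $Z_0$, and set
$$h(x)=\mathbb P_x(\tau<\tau_0).$$

**Lemma 7.** *Consider any process of kind (J) or (D) near a sink $x_*$. Its rates $\beta_\xi$, or its drift, may be perturbed by $O(1/K)$. For each small ball $\mathcal B$ around $x_*$, with exit time $\tau_{\rm out}$, there is a smaller concentric ball $\mathcal B'$ such that, for large $K$,*
$$\sup_{\mathcal B}\mathbb E_x(\tau_0\wedge\tau_{\rm out})\le K^n,\qquad\sup_{\mathcal B'}\mathbb P_x(\tau_{\rm out}<\tau_0)\le e^{-cK}.$$
*The exponent $n$ does not depend on the perturbation.*

*Proof.* Let $y$ be the displacement from the centre of $Z_0$. A quadratic Lyapunov function $Q$ for the linearized drift satisfies $LQ\le-c|y|^2+C/K$ in $\mathcal B$. So, for large fixed $R$, the process leaves $\mathcal B$ or reaches $\{|y|\le RK^{-1/2}\}$ in mean time $O(K)$.

Consider the annulus $r_K\le|y|\le2RK^{-1/2}$, where $r_K=R'/K$ in (J) and $r_K=cK^{-3}$ in (D). There,
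$$L|y|^{-k}\ge\frac{k|y|^{-k-2}}K\Big(ck-C-CR^2-\frac{C_k}{K|y|}\Big),$$
and the last term is absent in (D). Choose $k$, and then $R'$, large enough that $L|y|^{-k}\ge1$.

The function $|y|^{-k}$ is polynomially bounded in $K$ until the exit from the annulus. By optional stopping, the mean exit time is polynomial. Also, from $|y|\le RK^{-1/2}$, the probability of exiting inwards is at least a negative power of $K$. In (J), a bounded number of prescribed jumps then leads to $Z_0$, with probability at least $c$. Repeating these trials proves the first bound.

For small $\delta>0$, we have $Le^{\delta KQ}\le(C-c\delta K|y|^2)e^{\delta KQ}\le C'$. Dynkin's formula gives
$$\mathbb P_x(\tau_{\rm out}<\tau_0)\le e^{-c\delta K}\big(e^{\delta KQ(y)}+C'K^n\big).$$
This proves the second bound. ∎

**Lemma 8.** *Uniformly on compact subsets of $P$, $\mathbb E_x[(\tau\wedge\tau_0)^2]\le e^{o(K)}$.*

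*Proof.* We first show that, for each $\varepsilon>0$ and uniformly on compact sets,
$$\mathbb P_x(\tau\wedge\tau_0\le K^{n+1})\ge e^{-\varepsilon K}\quad\text{for large }K.\tag{9}$$
It suffices to treat convergent sequences of starting points. By the law of large numbers, with probability tending to one the process enters $\mathcal B'$, $\mathcal T$ or the $\eta$-ball around $z$ within a bounded time. Here $\eta>0$ is arbitrary. From $\mathcal B'$, use Lemma 7.

From the $\eta$-ball in (Sw), a segment of action $O(\eta)$ reaches the branch leading to $x'$. The large deviation lower bound then applies.

In (Ex), the inequality $u^TB_1<0$ shows that each state near $z$ admits a jump with $u\cdot\xi_I<0$ and $\beta_\xi(x)\ge c\,u\cdot x_I$. Prescribe such a jump at each step. Extinction follows after at most $C\eta K$ steps, all within distance $C\eta$ of $z$. At the $k$-th step from the end, $u\cdot x_I\ge ck/K$. The prescribed sequence therefore has probability at least
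$$\prod_{k\le C\eta K}\frac{ck}K\ge e^{-CK\eta\log(1/\eta)}.$$
Its conditional mean duration is $O(\log K)$. This proves (9).

Now work in a large compact set $\{m\le R\}$. A trial runs for time $K^{n+1}$ and then waits until the process is back in this set. By (1), $Le^{Km}\le e^{CK}$ everywhere, so $\mathbb Ee^{Km(X)}\le e^{CK}$ at the end of the first stage. By (1) again, the waiting time exceeds $t$ with probability at most $e^{K(C-ct)}$. Trial durations thus have polynomial second moments.

Each trial succeeds with conditional probability at least $e^{-\varepsilon K}$. By Minkowski's inequality, $\|\tau\wedge\tau_0\|_2\le K^Ce^{\varepsilon K}$. ∎

**Lemma 9.** *If $x_K\to x\in P$, then $\limsup K^{-1}\log h(x_K)\le-\min(W(x),S)$.*

*Proof.* Fix $\varepsilon>0$. Choose $\mathcal B$ such that $W\ge S-\varepsilon$ on its closure, and take $\mathcal B'$ from Lemma 7. Let $h_1(x)$ be the probability of reaching $\mathcal T$ before $\mathcal B'$.

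Let $Y$ be the union of $\mathcal T$, the set $\{m\ge R\}$, and a closed ball around $z$ on which $W\le\varepsilon$. On the event defining $h_1$, the process either reaches $Y$ by time $T$, or stays until time $T$ in a compact set without equilibria. Take $R$, and then $T$, large. The large deviation upper bound, (A2) and (A3) give
$$\limsup K^{-1}\log h_1(x_K)\le-\min(W(x),S)+\varepsilon.$$

Put $\bar h=\sup_{\mathcal B'}h$, so that $h\le h_1+\bar h$. Stopping at $\tau_0\wedge\tau_{\rm out}$ gives
$$\bar h\le\tfrac12\big(e^{-K(S-3\varepsilon)}+\bar h\big).$$
Hence $\bar h\le e^{-K(S-3\varepsilon)}$. Let $\varepsilon\to0$. ∎

## 5. Sharp asymptotics of $h$

**Lemma 10.** *Let a smooth vector field $v$ have a sink $z$ that attracts a forward invariant open neighbourhood. Let $\varphi_t$ be its flow, and let $f,f_1$ be smooth on that neighbourhood.*

*(a) If $f(z)=0$, then $\phi=\int_0^\infty f\circ\varphi_t\,dt$ is smooth and solves $v\cdot\nabla\phi=-f$.*

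*(b) If $f_1(z)<0$, then $v\cdot\nabla\phi+f_1\phi=-f$ has a smooth solution.*

*Proof.* Locally uniformly, $\varphi_t-z$ and all its spatial derivatives decay exponentially. This follows by induction from the variational equations. So the integral in (a) converges with all its derivatives. For (b), the same holds for
$$\phi=\int_0^\infty(f\circ\varphi_t)\exp\Big(\int_0^tf_1\circ\varphi_s\,ds\Big)dt.\qquad∎$$

The next lemma turns a logarithmic error bound into a sharp one. Put $\varpi=|x_I|$ in (Ex), and $\varpi=1$ in (Sw).

**Lemma 11.** *Let $s>0$. Suppose that functions $\Delta_K$ on the states in $\Omega$ vanish on $\mathcal T$ and satisfy, locally uniformly on $\Omega\cap P$,*
$$|\Delta_K|\le e^{-Kw+o(K)},\qquad|L\Delta_K|\le CK^{-s}\varpi e^{-Kw}\quad\text{off }\mathcal T.$$
*Then $|\Delta_K|\le CK^{-s}e^{-Kw}$, locally uniformly.*

*Proof.* Fix a compact $\mathcal C\subset\Omega\cap P$. Enlarge it so that it is forward invariant and contains a neighbourhood of $z$ in $P$. Let $D$ be a compact neighbourhood of $\mathcal C$ in $\Omega\cap P$, and let $\partial D$ be its boundary relative to $P$.

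*Step 1: a Lyapunov function.* In (Sw), let $g_0$ be a quadratic Lyapunov function for $v$ at $z$. In (Ex), let $g_0=u\cdot x_I+\varepsilon Q(y)$, where $Q$ is a quadratic Lyapunov function for $B_0$. By (4), near $z$ in $P$,
$$-v\cdot\nabla g_0\ge c(|x_I|+\varepsilon|y|^2),$$
with $c$ independent of $\varepsilon\le1$.

Extend $-v\cdot\nabla g_0$ from a neighbourhood of $z$ to a smooth function $\kappa$ on $\Omega$ that is positive on $(\Omega\cap P)\setminus\{z\}$. Set $g=\int_0^\infty\kappa\circ\varphi_t\,dt$. Then $v\cdot\nabla g=-\kappa$, $g\ge0$ on $\Omega\cap P$, and $g=g_0$ near $z$.

Increasing $\kappa$ near $\partial D$ does not change $g$ on $\mathcal C$. So we may assume that $g>g_*+2$ on $\partial D$, where $g_*=\max_{\mathcal C}g$.

*Step 2: supersolutions.* Put $\psi_\theta=e^{-Kw+\theta g}$. We claim that there are $\theta_0,\delta>0$ such that
$$L\psi_\theta\le-c\varpi\psi_\theta\quad\text{at all states of }D\setminus\mathcal T,\qquad\theta_0\le\theta\le\delta K.\tag{10}$$
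With $t=\theta/K$, Taylor's formula gives
$$L\psi_\theta/\psi_\theta=KH(x,-\nabla w+t\nabla g)+R_K,\qquad R_K=O(1).$$
We have $\nabla g\cdot A\nabla g\le C\kappa$ on $D$. In (Ex), this holds near $z$ because jumps with $\xi_I\ne0$ have rate $O(|x_I|)$, while the other jumps have $\xi\cdot\nabla g=O(\varepsilon|y|)$. Hence, for small $\delta$,
$$KH(x,-\nabla w+t\nabla g)\le\theta(-\kappa+Ct\kappa)\le-\theta\kappa/2.$$
Outside any fixed neighbourhood of $z$, this proves (10) once $\theta_0$ is large.

Near $z$ in (Sw),
$$R_K=-\tfrac12A(z):D^2w(z)+O(|x-z|+t+1/K)\le-\mu/2,$$
so (10) holds there too.

Near $z$ in (Ex), jumps with $\xi_I\ne0$ contribute $O(|x_I|)$ to $R_K$. The other jumps contribute $O(|x_I|+\varepsilon t)$, because $w$ vanishes on $\{x_I=0\}$. At a state outside $\mathcal T$ we have $|x_I|\ge1/K$, so $t\le\theta|x_I|$. Therefore
$$L\psi_\theta/\psi_\theta\le(-c\theta/2+C+C\varepsilon\theta)|x_I|,$$
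with $c,C$ independent of $\varepsilon$. Fixing $\varepsilon$ small and $\theta_0$ large completes the proof of (10).

*Step 3: comparison.* For large $C'$, the function
$$\psi=C'K^{-s}\psi_{\theta_0}+e^{-\delta K(g_*+1)}\psi_{\delta K}$$
satisfies $L(\psi\pm\Delta_K)<0$ on $D\setminus\mathcal T$. Near $\partial D$, we have $\psi\ge e^{\delta K-Kw}\ge|\Delta_K|$. On $\mathcal T$, we have $\Delta_K=0$. The maximum principle gives $|\Delta_K|\le\psi$ on $D$. On $\mathcal C$, the second term of $\psi$ is at most $e^{-\delta K-Kw}$. ∎

**Proposition 12.** *Locally uniformly on $\mathcal R$,*
$$h=K^{-\nu}b\,e^{-KW}(1+O(1/K)).$$
*In kind (D), also $K^{-1}\nabla h/h\to-\nabla W$.*

*Proof.* For smooth $\phi$, Taylor's formula gives
$$e^{Kw-\phi}Le^{-Kw+\phi}=v\cdot\nabla\phi-\tfrac12H_{pp}(x,-\nabla w):D^2w+O(1/K).\tag{11}$$

*Extinction.* The function $H_{pp}:D^2w$ vanishes on $N\cap\{x_I=0\}$, which is forward invariant. Lemma 10(a) therefore gives a smooth solution $b$ of (3) on $\Omega$, with $w$ in place of $W$, and $b=1$ on $\{x_I=0\}$.

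For $\phi=\log b$, the remainder in (11) is $O(|x_I|/K)$. Indeed, either $\beta_\xi=O(|x_I|)$, or all derivatives of $w$ and $\phi$ in the direction $\xi$ are $O(|x_I|)$. By Lemma 9, Lemma 11 applies to $\Delta_K=h-be^{-Kw}$ with $s=1$.

*Switching.* Let $\Phi$ be the standard normal distribution function. Set $\hat h=\Phi(\sqrt K\lambda)$, where $\lambda=\zeta+\zeta_1/K$ and $\zeta_1$ is to be chosen. Then
$$L\hat h=\sqrt{K/2\pi}\;e^{-K\lambda^2/2}\,\mathcal E,$$
where
$$\mathcal E=\sum_\xi\beta_\xi\int_0^{K[\lambda(x+\xi/K)-\lambda(x)]}e^{-\lambda(x)t-t^2/(2K)}dt\quad\text{in (J)},$$
$$\mathcal E=F\cdot\nabla\lambda-\tfrac12\lambda\,\nabla\lambda\cdot A\nabla\lambda+\tfrac1{2K}A:D^2\lambda\quad\text{in (D)}.$$
The function $\tilde H(x,s,p)=-H(x,-sp)/s$ is smooth, including at $s=0$. In both kinds,
$$\mathcal E=\tilde H(x,\zeta,\nabla\zeta)+K^{-1}\big(v\cdot\nabla\zeta_1+\tilde H_s(x,\zeta,\nabla\zeta)\,\zeta_1+f\big)+O(K^{-2}),$$
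with $f$ smooth and independent of $\zeta_1$.

The first term vanishes because $H(x,-\nabla w)=0$. At $z$, we have $\tilde H_s=-\frac12\nabla\zeta\cdot A\nabla\zeta=-\mu$. So Lemma 10(b) provides a $\zeta_1$ that cancels the second term. Hence $L\hat h=O(K^{-3/2})e^{-Kw}$.

On $\{\zeta\le0\}$, both $h$ and $\hat h$ are at most $e^{-Kw+o(K)}$. On $\{\zeta\ge0\}$, the same is true of $1-h$ and $1-\hat h$. For $1-h$, this follows from Lemmas 4 and 9 with the two sinks exchanged.

Lemma 11 now gives $h-\hat h=O(K^{-3/2})e^{-Kw}$. On $\mathcal R$, the Gaussian tail expansion yields the claim with
$$b=\frac{e^{-\zeta\zeta_1}}{\sqrt{2\pi}\,|\zeta|}.$$
This $b$ has the required normalization. It satisfies (3) by (11), because the tail expansion can be differentiated and $L\hat h/\hat h=O(1/K)$.

*The gradient.* In (D), the functions $y\mapsto h(x+y/K)/h(x)$ solve uniformly elliptic equations with uniformly smooth coefficients. They converge locally uniformly to $e^{-\nabla W(x)\cdot y}$. By interior Schauder estimates, their gradients converge as well. ∎

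## 6. The occupation measure of a cycle

A *cycle* starts in $Z_0$ and first leaves $Z_1$, at a time $\sigma'$. It ends at the next visit to $Z_0\cup\mathcal T$, at time $\sigma$.

For the cycle started at the centre of $Z_0$, let $G$ be the expected occupation measure. Let $t_K=\mathbb E\sigma$ be its total mass, and let $\pi_K=\mathbb P(X_\sigma\in\mathcal T)$. Scaling and Lemmas 8 and 9 give
$$t_K\ge\mathbb E\sigma'\ge cK^{-3},\qquad\sup_{Z_0}\mathbb E_x\sigma^2\le e^{o(K)},\qquad\pi_K\le e^{-KS+o(K)}.\tag{12}$$

Write $d_Kx$ for Lebesgue measure in (D), and for $K^{-d}$ times counting measure in (J). Let $L^*$ be the adjoint of $L$ with respect to $d_Kx$.

**Proposition 13.** *There are a ball $\mathcal B'$ around $x_*$ and a constant $c_1>0$ such that, on $\mathcal B'\setminus Z_2$,*
$$\frac G{t_K}=(1+o(1))\frac{(K/2\pi)^{d/2}}{\sqrt{\det\Sigma}}\,a\,e^{-KV}d_Kx+G'.$$
*The $o(1)$ is uniform, and $G'$ is a nonnegative measure of mass at most $e^{-c_1K}$.*

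*Proof.* *Step 1: an approximate invariant density.* Fix an integer $k$, and put $\rho=\exp(-KV+\sum_{i<k}K^{-i}\phi_i)$. Near $x_*$,
$$L^*\rho/\rho=\sum_{i<k}K^{-i}(v^-\cdot\nabla\phi_i+f_i)+O(K^{-k}),$$
where $f_i$ is smooth and depends only on $V,\phi_0,\dots,\phi_{i-1}$.

Here $f_0$ is the right side of (2). It vanishes at $x_*$ by the equation for $\Sigma$. Using Lemma 10(a), solve successively
$$v^-\cdot\nabla\phi_i=f_i(x_*)-f_i,\qquad\phi_i(x_*)=0.$$
Then $e^{\phi_0}=a$, and $L^*\rho/\rho=\lambda_K+O(K^{-k})$ for a constant $\lambda_K$.

Let $\chi$ be a cutoff equal to $1$ near $x_*$. The integral $\int\chi L^*\rho\,d_Kx=\int\rho L\chi\,d_Kx$ is exponentially small, whereas
$$\int\chi\rho\,d_Kx\sim(2\pi/K)^{d/2}\sqrt{\det\Sigma}.$$
So $\lambda_K=O(K^{-k})$, and $c_K:=L^*\rho/\rho=O(K^{-k})$.

We can write $L^*(\rho f)=\rho(\tilde Lf+c_Kf)$, where $\tilde L$ is a Markov generator. In (J), it has jumps $-\xi$ with rates $K(\beta_\xi e^{\xi\cdot\nabla V}+O(1/K))$. In (D), it has drift $v^-+O(1/K)$ and the same diffusion matrix as $L$.

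Thus Lemma 7 applies to both $L$ and $\tilde L$. Fix $\mathcal B,\mathcal B',n$ that work for both, and take $k=n+2$.

*Step 2: the density at the centre.* Let $G_{\mathcal B}$ be the occupation measure of the cycle stopped on leaving $\mathcal B$. Write its density as $\rho f$. Then $L^*(\rho f)=0$ in $\mathcal B\setminus Z_1$, and $f$ vanishes at the exit points of $\mathcal B$. By Lemmas 7 and 8, the measure $G-G_{\mathcal B}\ge0$ has exponentially small mass.

We claim that $f=(1+o(1))m_K$, for some number $m_K>0$, at all points where $Z_2$ can be entered. In (J) there is only one such point.

In (D), rescale by $x=x_*+A(x_*)^{1/2}y/K$. The operator $K^{-1}L^*$ converges to half the Laplacian, and the domains $\mathcal B\setminus Z_1$ exhaust $\mathbb R^d\setminus\{0\}$. Normalize $\rho f$ at one point of the unit sphere. By the Harnack and Schauder estimates, the normalized functions are precompact, and every limit is positive and harmonic on $\mathbb R^d\setminus\{0\}$. Such functions are radial, by Bôcher's theorem [ABR, Ch. 3]. Since $\rho\to1$ on $Z_2$, the claim follows.

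*Step 3: propagation.* Run the $\tilde L$-process until the time $\tilde\sigma$ at which it enters $Z_2$ or leaves $\mathcal B$. We have $\sup_x\tilde{\mathbb E}_x\tilde\sigma\le K^n$. Khasminskii's lemma gives
$$\tilde{\mathbb E}_x\exp(K^{-n-1}\tilde\sigma)\le(1-1/K)^{-1}.$$
Since $c_K=O(K^{-n-2})$, the Feynman–Kac formula yields, uniformly on $\mathcal B\setminus Z_2$,
$$f(x)=m_K\big[\tilde{\mathbb P}_x(\text{enter }Z_2\text{ before leaving }\mathcal B)+o(1)\big].$$
So $f\le(1+o(1))m_K$ on $\mathcal B\setminus Z_2$, and $f\sim m_K$ on $\mathcal B'\setminus Z_2$.

*Step 4: normalization.* We show that $G_{\mathcal B}(Z_2)\le Cm_KK^{-d}+CK^{-5}$. In (J), this is immediate.

In (D), take a fixed smooth function $\psi(y)$ equal to $|y|^2$ for $|y|\le1$ and to $0$ for $|y|\ge2$. Then $L\psi\ge cK$ on $Z_2$, and $|L\psi|\le CK$. Dynkin's formula gives $\int L\psi\,dG_{\mathcal B}=O(K^{-4})$. The bound follows from Step 3, applied on $1\le|y|\le2$.

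Together with Step 3 and $t_K\ge cK^{-3}$, this shows that
$$t_K\sim m_K(2\pi/K)^{d/2}\sqrt{\det\Sigma}.$$
The proposition follows, with $G'=(G-G_{\mathcal B})/t_K$. ∎

## 7. Proof of Theorem 1

Take $r$ so small that $\{V\le3r\}\subset\mathcal B'$ and $3r<\min(S,c_1/2)$. Choose $U$ with compact closure in $\mathcal R\cap\{0<V<3r\}$, and with $v\cdot\nabla V>0$ on that closure. Put
$$I_K=\int_U\omega(V)\,ab\,(v\cdot\nabla V)\,e^{-K\Psi}dx.$$
An instanton crosses the shell, and $\Psi$ is at most a constant times the squared distance to it. Hence
$$cK^{-(d-1)/2}\le I_K\le C.\tag{13}$$

**The flux identity.** Let $\chi=\int_V^\infty\omega(s)\,ds$, extended by $0$ outside $\{V\le2r\}$. We have $\pi_K=\mathbb E(\chi h)(X_{\sigma'})$ and $(\chi h)(X_\sigma)=0$. Also, $Lh=0$ outside $Z_0\cup\mathcal T$. Dynkin's formula between $\sigma'$ and $\sigma$ therefore gives
$$\pi_K=\int j\,dG,\qquad j=\chi Lh-L(\chi h).\tag{14}$$
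Explicitly,
$$j=K\sum_\xi\beta_\xi(x)\big[\chi(x)-\chi(x+\xi/K)\big]h(x+\xi/K)\quad\text{in (J)},$$
$$j=-hL\chi-K^{-1}\nabla\chi\cdot A\nabla h\quad\text{in (D)}.$$
So $j$ is supported within $O(1/K)$ of the shell $\{r\le V\le2r\}$.

**Evaluation of the flux.** For $|s'-s|\le C/K$,
$$\omega(s')=\omega(s)(1+O(K^{-1/2}))+O(K^{-\infty}),\qquad K^{-1}\omega'=O(K^{-1/2})\,\omega+O(K^{-\infty}).\tag{15}$$
Here $O(K^{-\infty})$ means smaller than every power of $K$. To see (15), treat separately the points within $K^{-1/4}$ of $r$ or $2r$.

By (15) and Proposition 12, on $U$,
$$j=K^{-\nu}b\,e^{-KW}\big[(1+o(1))\,\omega(V)\,v\cdot\nabla V+O(K^{-\infty})\big].$$
On the whole support of $j$, we have $S-3r\le W\le S$. Lemma 9 gives $|j|\le e^{-KW+o(K)}$ there. In (D), this also uses the interior gradient estimate at scale $1/K$.

Now insert Proposition 13 into (14). The measure $G'$ contributes at most $e^{-K(S+c_1/2)+o(K)}$ to $\pi_K/t_K$. Outside $U$, we have $\Psi\ge c$ on the support of $j$, so that region contributes at most $e^{-K(S+c)+o(K)}$. By (13), both contributions are negligible, and so is the $O(K^{-\infty})$ term.

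In (J), it remains to replace a lattice sum by an integral. The region $\{\Psi>K^{-1/2}\}$ is negligible in both. Since $\Psi$ is smooth and nonnegative near $\overline U$, we have $|\nabla\Psi|^2\le C\Psi$. So on the remaining region, $K\Psi$ varies by $O(K^{-1/4})$ across a lattice cell. With (15), this justifies the replacement.

We have proved that
$$\pi_K/t_K\sim\Lambda_K.\tag{16}$$

**Renewal.** Uniformly for $x\in Z_0$, a cycle from $x$ has mean length $(1+o(1))t_K$, and ends in $\mathcal T$ with probability $(1+o(1))\pi_K$. In (J), this is trivial.

In (D), both that probability and $\mathbb E_x(\sigma-\sigma')$ are positive $L$-harmonic functions in $Z_1$. After rescaling $Z_1$ to unit size, the Harnack and gradient estimates bound their relative oscillation on $Z_0$ by $O(1/K)$. In the same scaling, $K^3\mathbb E_x\sigma'$ converges to the Brownian mean exit time from the unit ball. So its relative oscillation on $Z_0$ also tends to zero.

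Apply the Markov property at $\sigma$, and take the supremum and the infimum over $Z_0$. This gives $\mathbb E_x\tau\sim t_K/\pi_K$ on $Z_0$.

For the law, fix $s>0$ and put $\lambda=s\pi_K/t_K$. By (12) and the Cauchy–Schwarz inequality, uniformly on $Z_0$,
$$\mathbb E_x[e^{-\lambda\sigma};X_\sigma\in\mathcal T]=(1+o(1))\pi_K,\qquad\mathbb E_x[e^{-\lambda\sigma};X_\sigma\in Z_0]=1-(1+s+o(1))\pi_K.$$
The same argument with suprema and infima gives $\mathbb E_xe^{-\lambda\tau}\to1/(1+s)$.

Finally, let $x$ range over a compact subset of the basin of $x_*$. Then $h(x)\to0$ uniformly, by (5) and Lemma 9. Also $\mathbb E_x(\tau\wedge\tau_0)\le e^{o(K)}$, by Lemma 8. Both limits therefore extend to such $x$. By (16), Theorem 1 follows. ∎

## 8. Proof of Theorem 2

By Theorem 1,
$$\mathbb E_x\tau\sim\frac{(2\pi)^{d/2}\sqrt{\det\Sigma}}{I_K}\,K^{\nu-d/2}e^{KS}.\tag{17}$$

**(a)** Combine (13) and (17).

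**(b)** Up to an exponentially small error, $I_K=\int fe^{-K\Psi}dx$ with $f\in C_c^\infty(U)$. The phase $\Psi$ is nonnegative, and it is analytic near $\mathcal M$ by Proposition 6 and the analytic stable manifold theorem.

By resolution of singularities [AGV, Ch. 7] and a partition of unity, such an integral has an asymptotic expansion in terms $K^{-\beta}(\log K)^k$. Here $0\le k<d$, and $\beta$ runs through finitely many arithmetic progressions of nonnegative rationals. By (13), the expansion is nonzero. Its leading term is positive and has $0\le\beta\le(d-1)/2$. Insert this term in (17).

**(c)** Along an instanton, put $\Theta=D^2\Psi$. Since $\nabla\Psi=0$ there, we have $\Theta\dot\gamma=0$. Let $Y_+$ and $Y$ be the linearized flows of $v^+=H_p(x,\nabla V)$ and of $v$ along $\gamma$.

For any vectors $e,e'$, the pairs $(Y_+e,\ D^2V\,Y_+e)$ and $(Ye',\ -D^2W\,Ye')$ solve the linearized Hamiltonian system. Their symplectic product is conserved, so $Y^T\Theta Y_+$ is constant. In particular, the rank of $\Theta$ is constant.

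Both $Y$ and $Y_+$ map $\dot\gamma(0)$ to $\dot\gamma(t)$. Taking determinants on the quotient by $\dot\gamma$ shows that
$$|\dot\gamma|^{-2}\,{\det}'\Theta\,\det Y\,\det Y_+$$
is constant. On the other hand, (2) and (3) give
$$\frac d{dt}\log(ab)=-\frac12(\operatorname{div}v^++\operatorname{div}v)=-\frac12\frac d{dt}\log(\det Y_+\det Y).$$
Hence $c_\gamma$ is constant.

Nondegenerate instantons meet $\{V=r\}$ at isolated zeros of $\Psi$ on that compact surface, so there are finitely many. Laplace's method in the normal directions gives
$$I_K\sim(2\pi/K)^{(d-1)/2}\sum_\gamma c_\gamma\int\omega(V(\gamma))\,v\cdot\nabla V\,dt=(2\pi/K)^{(d-1)/2}\sum_\gamma c_\gamma.$$
Insert this in (17).

**(d)** The computation in (c) now holds along the whole of $\gamma$. As $t\to\infty$,
$$\Theta\to\Theta_\infty=D^2V(z)+\nabla\zeta(z)\nabla\zeta(z)^T.$$
This limit is singular. It has rank at least $d-1$ because $D^2V(z)$ is invertible. So $\gamma$ is nondegenerate.

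Let the unit vector $n$ span $\ker\Theta_\infty$. Then $\dot\gamma/|\dot\gamma|$ accumulates only at $\pm n$, and
$$\det D^2V(z)=-{\det}'\Theta_\infty\,(\nabla\zeta(z)\cdot n)^2.$$
With $p=-\zeta\nabla\zeta$ and $H=0$, we have along $\gamma$
$$\zeta\dot\zeta=-p\cdot H_p=-\tfrac12p\cdot Ap+O(|p|^3)=-(\mu+o(1))\zeta^2.$$
Thus $b|\dot\gamma|\to\mu/(\sqrt{2\pi}\,|\nabla\zeta(z)\cdot n|)$. Since $c_\gamma$ is constant, $a(\gamma(t))$ converges to a positive limit $a_\infty$, and
$$c_\gamma=\frac{a_\infty\,\mu}{\sqrt{2\pi|\det D^2V(z)|}}.$$
By (2), $1/a_\infty$ is the exponential of the integral in the statement. Substituting in (c) completes the proof. ∎
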